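\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{hyp}{Assumption}
\numberwithin{hyp}{section}
\newtheorem{claim}{Property}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Dynamical coherence under\\ slow growth along the center}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the center-stable bundle of a $C^1$ partially hyperbolic diffeomorphism is uniquely integrable whenever the derivative grows along the center at most like $n\log n$, in any dimension. We also construct a smooth example with growth $O(n(\log n)^{2+\varepsilon})$ in which no foliation is tangent to this bundle. All center Lyapunov exponents of the example vanish, so subexponential center growth does not imply dynamical coherence.
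\end{abstract}

\tableofcontents

\section{Introduction}

A partially hyperbolic diffeomorphism $f$ of a closed manifold $M$ preserves a splitting
\[
TM=E^s\oplus E^c\oplus E^u
\]
into a contracted, an intermediate and an expanded bundle. The bundles $E^s$ and $E^u$ are always tangent to foliations \cite{BP,HPS}. One calls $f$ \emph{dynamically coherent} if $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$ are tangent to invariant foliations as well. These two bundles are in general only continuous, or H\"older continuous when $f$ is smooth. Peano's theorem provides curves tangent to them, but the curves may branch, and they need not fit together into submanifolds.

Both kinds of failure occur. Wilkinson \cite{Wil} observed that the Borel--Smale automorphism of a nilmanifold has a non-involutive center bundle, and Hammerlindl \cite{Ham} obtained incoherent examples which are center bunched. Rodriguez Hertz, Rodriguez Hertz and Ures \cite{HHU16} found an example on $\mathbb T^3$ in which center curves merge. Robustly transitive examples in dimension three are due to Bonatti, Gogolev, Hammerlindl and Potrie \cite{BGHP}.

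The known sufficient conditions are of several types. Some concern the geometry of the strong foliations in the universal cover \cite{Brin,BBI}. Others combine involutivity with regularity of the bundle, or of its smooth approximations \cite{BW,LTW,Yao}. A third type uses only the growth of the iterates: if $E^{cs}$ is \emph{Lyapunov stable}, meaning that short paths tangent to it stay short under all forward iterates, then it is uniquely integrable. This goes back to Hirsch, Pugh and Shub \cite[Section 7]{HPS}; see \cite[Theorem 7.5]{HHU07} and \cite{BZ}. In terms of the sequence
\begin{equation}\label{eq:an}
a_n(f)=\max_{0\le k\le n}\ \sup_{z\in M}\big\|Df^k|_{E^c(z)}\big\|,
\end{equation}
it gives integrability when $a_n(f)$ is bounded. This leaves the question of how much growth can be allowed, and in particular whether the vanishing of all center Lyapunov exponents forces coherence. To our knowledge this was not known. In rigidity theory, subexponential center growth and coherence appear as separate hypotheses; see for instance \cite{DZ}.

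In this paper we answer the question up to one logarithmic factor. Our main result (Theorem \ref{thm:main}) is that $E^{cs}$ is uniquely integrable as soon as
\begin{equation}\label{eq:series}
\sum_{n\ge 0}\frac1{a_n(f)}=\infty .
\end{equation}
If \eqref{eq:series} holds for $f$ and for $f^{-1}$, then $f$ is dynamically coherent. The map need only be $C^1$ and the center may have any dimension. The theorem is proved under a weaker hypothesis which also contains Lyapunov stability. In the opposite direction (Theorem \ref{thm:example}), for every $\varepsilon>0$ we construct a $C^\infty$ partially hyperbolic diffeomorphism with
\[
a_n(f)=O\big(n(\log n)^{2+\varepsilon}\big),\qquad a_n(f^{-1})=O(n^4),
\]
such that no foliation is tangent to $E^{cs}$, and none to $E^c$.

Condition \eqref{eq:series} is a dynamical analogue of Osgood's uniqueness condition \cite{Osg}. As in \cite{HPS}, the proof plays the expansion along $E^u$ against the slow growth along $E^{cs}$. With unbounded growth, this comparison is available at the $n$-th iterate only along paths of length about $1/a_n(f)$. We therefore advance in short steps and give up a fixed number of iterates at each step. The main difficulty is to obtain involutivity as well as uniqueness of curves. For this we run the induction on a whole convex family of paths at once.

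The example uses a mechanism from \cite{HHU16}, in which a circle direction and a fibre direction exchange their roles between a repeller and an attractor. In \cite{HHU16} the center curves merge because the center has a nonzero exponent. We replace that exponent by the distortion of a circle flow at a flat fixed point, a source of slow growth studied by Polterovich and Sodin \cite{PS}.

\paragraph{Outline} Section \ref{sec:prelim} fixes the definitions and records two elementary lemmas. Section \ref{sec:lifts} shows that the endpoint of a short center-stable path is determined by its starting point and the endpoint of its projection (Proposition \ref{prop:endpoint}). Section \ref{sec:main} contains the integrability theorem and the example. An estimate for circle flows is proved in the Appendix.

\section{Partial hyperbolicity and tangent paths}\label{sec:prelim}

Throughout, $M$ is a closed Riemannian manifold with distance $d$.

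\begin{definition}[Partial hyperbolicity]
A $C^1$ diffeomorphism $f$ of $M$ is \emph{partially hyperbolic} if there are a continuous $Df$-invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles and constants $C>0$, $\mu\in(0,1)$ such that
\[
|Df^nv^s|\le C\mu^n\min\{1,|Df^nv^c|\},\qquad \max\{1,|Df^nv^c|\}\le C\mu^n|Df^nv^u|
\]
for all $n\ge0$ and all unit vectors $v^s\in E^s$, $v^c\in E^c$, $v^u\in E^u$ based at a common point.
\end{definition}

\begin{definition}[Unique integrability]
Let $E$ be a continuous subbundle of $TM$. An \emph{$E$-path} is a Lipschitz path whose derivative lies in $E$ almost everywhere. A \emph{foliation tangent to $E$} is a $C^0$ foliation whose leaves are $C^1$ immersed submanifolds with tangent spaces given by $E$. The bundle $E$ is \emph{uniquely integrable} if there is such a foliation and every $E$-path stays in one of its leaves.
\end{definition}

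Besides \eqref{eq:an}, we use a nonlinear measure of growth.

\begin{definition}[Stability lengths]
For $\rho>0$ and $n\ge0$, let $r_n(\rho)$ be the largest $r\in(0,\rho]$ such that every $E^{cs}$-path $\gamma$ of length at most $r$ satisfies
\[
\operatorname{length}(f^k\circ\gamma)\le\rho\qquad\text{for }0\le k\le n .
\]
\end{definition}

The supremum of the admissible $r$ is admissible, as one sees by passing to subpaths. The sequence $r_n(\rho)$ is positive and nonincreasing in $n$. Lyapunov stability of $E^{cs}$ means that $\inf_n r_n(\rho)>0$ for every $\rho>0$.

\begin{lemma}\label{lem:growth}
If \eqref{eq:series} holds, then $r_n(\rho)^{1/n}\to1$ and $\sum_n r_n(\rho)=\infty$ for every $\rho>0$.
\end{lemma}

\begin{proof}
Write $a_n=a_n(f)$. We have $a_n\ge1$ and $a_{n+m}\le a_na_m$, so $a_n^{1/n}$ converges to a limit which is at least $1$. By \eqref{eq:series} the limit equals $1$. The angle between $E^s$ and $E^c$ is bounded below and $Df^k|_{E^s}$ is bounded. Hence $\|Df^k|_{E^{cs}}\|\le Ca_n$ for $0\le k\le n$, with $C\ge 1$, and so $\rho/(Ca_n)\le r_n(\rho)\le\rho$.
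\end{proof}

Write tangent vectors as $v=v^{cs}+v^u$, and let $\mathcal C$ be the cone field $\{|v^{cs}|\le|v^u|\}$. We call $(z,z')$ an \emph{unstable pair} if $d(z,z')$ is less than the injectivity radius and $\exp_z^{-1}z'\in\mathcal C$. The case $z=z'$ is allowed. The following form of the cone criterion is standard.

\begin{lemma}\label{lem:cone}
There are $N\ge1$ and $\rho_0>0$ with the following property. Put
\[
d_n(z,z')=\max_{0\le k\le n}d(f^{Nk}z,f^{Nk}z').
\]
If $(z,z')$ is an unstable pair and $d_n(z,z')\le\rho_0$, then $d_k(z,z')\le 2^{k-n}d_n(z,z')$ for $0\le k\le n$.
\end{lemma}

\begin{proof}
For large $N$, the map $g=f^N$ satisfies $|Dg\,v^{cs}|\le\frac12|Dg\,v^u|$ and $|Dg\,v|\ge3|v|$ for all $v\in\mathcal C$. Since $g$ is $C^1$ and $M$ is compact,
\[
\exp_{gz}^{-1}(gz')=Dg\big(\exp_z^{-1}z'\big)+o\big(d(z,z')\big)
\]
uniformly in $z$. So for small $\rho_0$, every unstable pair with $d(z,z')\le\rho_0$ is mapped by $g$ to an unstable pair, and its distance is at least doubled. Applying this $n$ times proves the lemma.
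\end{proof}

\section{Center-stable lifts of paths}\label{sec:lifts}

In this section $f$ is partially hyperbolic and satisfies the following assumption.

\begin{hyp}[Slow growth]\label{hyp:slow}
For every $\rho>0$,
\[
\lim_{n\to\infty}r_n(\rho)^{1/n}=1\qquad\text{and}\qquad\sum_{n\ge0}r_n(\rho)=\infty .
\]
\end{hyp}

Take $N$, $\rho_0$ and $d_n$ from Lemma \ref{lem:cone}, and set
\[
\rho=\rho_0/26,\qquad s_n=\tfrac12\,r_{Nn}(\rho),\qquad \sigma_n=c\,(2/3)^n .
\]
By the first part of Assumption \ref{hyp:slow}, we can fix $c>0$ so that
\begin{equation}\label{eq:sigma}
\sigma_n\le s_n\qquad\text{for all }n\ge0 .
\end{equation}
By the second part, and because $r_n(\rho)$ is nonincreasing,
\begin{equation}\label{eq:div}
\sum_{j\ge1}s_{n+5j}=\infty\qquad\text{for all }n\ge0 .
\end{equation}
The number $s_n$ will be the length of a step, and $\sigma_n$ the spacing between the paths that we compare.

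\subsection{Local coordinates}

Fix $z_0\in M$. The exponential map at $z_0$ gives coordinates $(x,u)\in E^{cs}(z_0)\times E^u(z_0)$. We refer to $x$ as the \emph{projection} of the point $(x,u)$. For small $\delta>0$, the box $Q=\{|x|<5\delta,\ |u|<5\delta\}$ has these properties:
\begin{enumerate}
\item[(i)] on $Q$, the bundle $E^{cs}$ is the graph of a continuous field of linear maps $\Omega(x,u)\colon E^{cs}(z_0)\to E^u(z_0)$ with $\|\Omega\|\le\frac12$;
\item[(ii)] the length of an $E^{cs}$-path in $Q$ is at most twice the length of its projection;
\item[(iii)] two points of $Q$ with the same projection form an unstable pair.
\end{enumerate}
Cutting a path into $K$ pieces and using (ii), we obtain for every integer $K\ge1$:
\begin{equation}\label{eq:short}
\begin{gathered}
\text{if an $E^{cs}$-path in $Q$ has a projection of length at most $Ks_n$,}\\
\text{then its endpoints $z,z'$ satisfy $d_n(z,z')\le K\rho$.}
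\end{gathered}
\end{equation}

A \emph{lift} of a Lipschitz path $\beta$ in $E^{cs}(z_0)$ is an $E^{cs}$-path with projection $\beta$. Equivalently, it is a path $(\beta,u)$ such that
\[
\dot u=\Omega(\beta,u)\,\dot\beta .
\]
By the Peano--Carath\'eodory theorem, lifts with a given starting point exist as long as they remain in $Q$. We do not yet know that they are unique.

Fix a point $p=(0,u_0)$ with $|u_0|<\delta$. Let $\mathcal B$ be the set of $1$-Lipschitz paths $\beta\colon[0,\delta]\to E^{cs}(z_0)$ with $\beta(0)=0$. This set is convex. Lifts of elements of $\mathcal B$ will always start at $p$. By (i), they are defined on $[0,\delta]$ and stay in $\{|x|\le\delta,\ |u|<2\delta\}$. From any point of the latter set, every segment in $\{|x|\le\delta\}$ starting at its projection can be lifted inside $Q$.

\subsection{Dependence on the projected path}

For $t\in[0,\delta]$ and $n\ge0$, let $P(t,n)$ be the following statement:
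\begin{quote}
whenever $\beta,\tilde\beta\in\mathcal B$ satisfy $\|\beta-\tilde\beta\|_\infty\le\sigma_n$, and $\gamma,\tilde\gamma$ are any lifts of them, we have $d_n(\gamma(t),\tilde\gamma(t))\le2\rho$.
\end{quote}

\begin{lemma}[One step]\label{lem:step}
Let $n\ge5$ and $0\le t\le t'\le\delta$ with $t'-t\le s_n$. Then $P(t,n)$ implies $P(t',n-5)$.
\end{lemma}

\begin{proof}
Let $\|\beta-\tilde\beta\|_\infty\le\sigma_{n-5}$, and let $\gamma,\tilde\gamma$ be lifts. Since $(3/2)^5<8$, we have $\sigma_{n-5}\le8\sigma_n$. The paths $\beta_i=\beta+\frac i8(\tilde\beta-\beta)$, $0\le i\le8$, belong to $\mathcal B$, and consecutive ones are within $\sigma_n$ of each other. Choose lifts $\gamma_i$ of $\beta_i$ with $\gamma_0=\gamma$ and $\gamma_8=\tilde\gamma$. Applying $P(t,n)$ eight times gives $d_n(\gamma(t),\tilde\gamma(t))\le16\rho$. By \eqref{eq:short}, each of $\gamma$ and $\tilde\gamma$ moves by at most $\rho$ in the metric $d_n$ between the times $t$ and $t'$. Thus
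\[
d_n(\gamma(t'),\tilde\gamma(t'))\le18\rho .
\]

Now lift the segment from $\beta(t')$ to $\tilde\beta(t')$, starting at $\gamma(t')$, and call the endpoint $q$. By \eqref{eq:sigma}, the length of the segment is at most $8s_n$, and also at most $s_{n-5}$. Hence \eqref{eq:short} gives
\[
d_n(\gamma(t'),q)\le8\rho,\qquad d_{n-5}(\gamma(t'),q)\le\rho .
\]
The points $q$ and $\tilde\gamma(t')$ have the same projection, so they form an unstable pair. They satisfy $d_n(q,\tilde\gamma(t'))\le26\rho=\rho_0$. By Lemma \ref{lem:cone},
\[
d_{n-5}(q,\tilde\gamma(t'))\le\tfrac{26}{32}\rho\le\rho .
\]
The triangle inequality yields $d_{n-5}(\gamma(t'),\tilde\gamma(t'))\le2\rho$.
\end{proof}

\begin{proposition}[Independence of the path]\label{prop:endpoint}
Consider two $E^{cs}$-paths starting at $p$ whose projections have length at most $\delta$. If the projections have the same endpoint, then so do the paths.
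\end{proposition}

\begin{proof}
We first show that $P(\delta,n)$ holds for every $n\ge0$. By \eqref{eq:div}, there is $J$ with $\sum_{j=1}^Js_{n+5j}\ge\delta$. The statement $P(0,n+5J)$ is true because all lifts start at $p$. We reach $P(\delta,n)$ from it by $J$ applications of Lemma \ref{lem:step}.

Parametrize each of the two paths by the arclength of its projection, and extend it by a constant to $[0,\delta]$. They become lifts $\gamma,\tilde\gamma$ of paths $\beta,\tilde\beta\in\mathcal B$ with $\beta(\delta)=\tilde\beta(\delta)$. Fix $n$ and put
\[
K=\lceil2\delta/\sigma_n\rceil,\qquad \beta_i=\beta+\tfrac iK(\tilde\beta-\beta),\quad 0\le i\le K .
\]
Choose lifts $\gamma_i$ of $\beta_i$ with $\gamma_0=\gamma$ and $\gamma_K=\tilde\gamma$. All the $\beta_i$ have the same endpoint. So $(\gamma_i(\delta),\gamma_{i+1}(\delta))$ is an unstable pair, and by $P(\delta,n)$ its $d_n$-distance is at most $2\rho\le\rho_0$. Lemma \ref{lem:cone} gives $d(\gamma_i(\delta),\gamma_{i+1}(\delta))\le2^{-n}\rho_0$. Summing over $i$,
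\[
d(\gamma(\delta),\tilde\gamma(\delta))\le\Big(\frac{2\delta}{c}\Big(\frac32\Big)^n+1\Big)2^{-n}\rho_0 .
\]
The right-hand side tends to $0$ as $n\to\infty$.
\end{proof}

\section{Center growth and dynamical coherence}\label{sec:main}

\subsection{The integrability theorem}

We first list some situations in which the results of Section \ref{sec:lifts} apply.

\begin{example}\label{ex:cases}
Assumption \ref{hyp:slow} holds in each of the following cases.
\begin{enumerate}
\item \textbf{Lyapunov stability.} The numbers $r_n(\rho)$ are then bounded below.
\item \textbf{Almost linear growth.} If $a_n(f)=O(n\log n)$, or even $a_n(f)=O(n\log n\log\log n)$, then \eqref{eq:series} holds and Lemma \ref{lem:growth} applies.
\item \textbf{Linear growth along a subsequence.} Since $a_n(f)$ is nondecreasing, convergence of the series in \eqref{eq:series} would force $n/a_n(f)\to0$. So $\liminf_n a_n(f)/n<\infty$ is enough.
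\end{enumerate}
\end{example}

\begin{theorem}[Integrability]\label{thm:main}
Let $f$ be a $C^1$ partially hyperbolic diffeomorphism of a closed manifold. Suppose that $\sum_n1/a_n(f)=\infty$ or, more generally, that Assumption \ref{hyp:slow} holds. Then $E^{cs}$ is uniquely integrable and its foliation is $f$-invariant.

If both $f$ and $f^{-1}$ satisfy the hypothesis, then $f$ is dynamically coherent and $E^c$ is uniquely integrable.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:growth}, it is enough to work under Assumption \ref{hyp:slow}. Fix $z_0\in M$ and use the coordinates of Section \ref{sec:lifts}. Let $B=\{|x|<\delta/3\}$. For $|u|<\delta$ and $x\in B$, let $(x,h_u(x))$ be the endpoint of a lift of the segment $[0,x]$ starting at $(0,u)$. By Proposition \ref{prop:endpoint}, it does not depend on the lift. Concatenating with this lift and applying the proposition again, we find:
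\begin{equation}\label{eq:trap}
\begin{gathered}
\text{an $E^{cs}$-path which starts on the graph of $h_u$, and whose projection}\\
\text{lies in $B$ and has length at most $2\delta/3$, stays on that graph.}
\end{gathered}
\end{equation}

Apply \eqref{eq:trap} to a lift of the segment between two points $x,x'\in B$. Writing $x_t=x+t(x'-x)$, we get
\[
h_u(x')-h_u(x)=\int_0^1\Omega\big(x_t,h_u(x_t)\big)(x'-x)\,dt .
\]
Hence $h_u$ is Lipschitz. It follows that it is $C^1$, with $Dh_u(x)=\Omega(x,h_u(x))$. So its graph is tangent to $E^{cs}$.

Consider the map $\Psi(x,u)=(x,h_u(x))$. Suppose that $h_u(x)=h_{u'}(x)$. The lift of $[0,x]$ from $(0,u')$, traversed backwards, stays on the graph of $h_u$ by \eqref{eq:trap}. Therefore $u'=u$, and $\Psi$ is injective. It is also continuous. Indeed, if $(x_j,u_j)\to(x,u)$, the corresponding lifts are uniformly Lipschitz, and each of their limits is a lift of $[0,x]$ from $(0,u)$. By invariance of domain, $\Psi$ is a homeomorphism onto a neighbourhood of $z_0$.

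By \eqref{eq:trap}, the $u$-component of $\Psi^{-1}$ is locally constant along every $E^{cs}$-path in this neighbourhood. Thus the charts $\Psi$ attached to the various points $z_0$ are compatible. They define a foliation tangent to $E^{cs}$, and the leaf through a point is the set of all points joined to it by an $E^{cs}$-path. This proves unique integrability. The foliation is invariant because $f$ and $f^{-1}$ send $E^{cs}$-paths to $E^{cs}$-paths.

If $f^{-1}$ also satisfies the hypothesis, we obtain in the same way an invariant foliation tangent to $E^{cu}$. The two foliations are transverse, so the intersections of their plaques form a foliation tangent to $E^c$. An $E^c$-path locally stays in a plaque of each of the two, and hence in a center leaf.
\end{proof}

\subsection{An incoherent example with vanishing center exponents}

\begin{theorem}[Failure just above the threshold]\label{thm:example}
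For every $\varepsilon>0$ there is a $C^\infty$ flow on a closed $7$-manifold whose time-one map $f$ is partially hyperbolic and has the following properties:
\begin{enumerate}
\item[(a)] $a_n(f)=O\big(n(\log n)^{2+\varepsilon}\big)$ and $a_n(f^{-1})=O(n^4)$;
\item[(b)] no foliation, invariant or not, is tangent to $E^{cs}$, and no foliation is tangent to $E^c$.
\end{enumerate}
In particular, all center Lyapunov exponents of all $f$-invariant measures are zero, and $f$ is not dynamically coherent.
\end{theorem}

\begin{proof}
\emph{The manifold.} Take a totally real cubic number field, with real embeddings $\iota_1,\iota_2,\iota_3$. Its ring of integers embeds as a lattice $\mathcal L\subset\R^3$. By Dirichlet's unit theorem, the vectors $(\log\iota_i(\eta))_{i=1}^3$, with $\eta$ a totally positive unit, form a lattice $\Lambda$ in the plane $\Pi=\{\alpha_1+\alpha_2+\alpha_3=0\}$. The maps
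\[
(\alpha,\xi)\mapsto\big(\alpha-\lambda,\ (e^{\lambda_i}\xi_i)_{i=1}^3+l\big),\qquad\lambda\in\Lambda,\ l\in\mathcal L,
\]
form a group acting freely, properly and cocompactly on $\Pi\times\R^3$. Let $S$ be the quotient, a closed $5$-manifold, and put
\[
M=(\R/8\Z)\times(\R/\Z)\times S .
\]
We use the local coordinates $(\theta,y,\alpha_1,\alpha_2,\xi_1,\xi_2,\xi_3)$, with $\theta\in[-4,4]$ and $\alpha_3=-\alpha_1-\alpha_2$. The vector fields
\[
\partial_\theta,\quad\partial_y,\quad\partial_{\alpha_1},\quad\partial_{\alpha_2},\quad \Xi_i=e^{-\alpha_i}\partial_{\xi_i}\quad(i=1,2,3)
\]
descend to $M$. We choose the metric in which they are orthonormal.

\medskip
\emph{The flow.} Let $\kappa=2/\varepsilon$. On $\R/\Z$ define the smooth function
\[
X(y)=c_0\exp\big(-|\sin\pi y|^{-\kappa}\big),\qquad X(0)=0,
\]
where $c_0\in(0,1)$ is so small that $|X'|\le\frac1{10}$. Let $\varphi_t$ be the flow of $X\partial_y$, and put
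\[
p_t(y)=\varphi_t'(y),\qquad J_t(y)=\int_0^tp_s(y)\,ds,\qquad G(t)=(1+t)\log^{2+\varepsilon}(2+t).
\]
For $0<y<1$ we have $p_t(y)=X(\varphi_ty)/X(y)$, and therefore
\begin{equation}\label{eq:J}
J_t(y)=\frac{\varphi_t(y)-y}{X(y)}\le\frac1{X(y)} .
\end{equation}
From $|X'|\le\frac1{10}$ and $\partial_yp_t=p_t\int_0^tX''(\varphi_sy)\,p_s\,ds$ we get the crude bounds
\begin{equation}\label{eq:crude}
e^{-t/10}\le p_t\le e^{t/10},\qquad|\partial_yp_t|\le Ce^{t/5}\qquad(t\ge0).
\end{equation}
The following finer bounds are proved in the Appendix.

\begin{proposition}\label{prop:circle}
There is $C$ such that, for all $y$ and all $t\ge0$,
\[
p_t+\frac{1+|\partial_yp_t|+J_t+|\partial_yJ_t|}{p_t}\le C\,G(t).
\]
\end{proposition}

Choose smooth functions $Y(\theta)$, $v(\theta)$ and $\chi(\theta,y)$ as follows.
\begin{itemize}
\item $Y$ is odd and positive on $(0,4)$. It equals $\theta$ on $[0,2]$ and $(4-\theta)^3$ on $[3,4]$.
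\item $v$ is even. It equals $1$ on $[0,1]$ and $0$ on $[2,4]$, and $v'<0$ on $(1,2)$.
\item $\chi\ge-\frac12$ everywhere. It equals $-X'(y)$ for $|\theta|\le2$, and $1$ for $|\theta|\ge3$.
\end{itemize}
Let $f^t$ be the flow of the vector field
\[
Y(\theta)\,\partial_\theta+X(y)\,\partial_y+\partial_{\alpha_1}+\chi(\theta,y)\,\partial_{\alpha_2}+v(\theta)\,\Xi_2,
\]
and let $f=f^1$. Along orbits $|\theta|$ is nondecreasing. So an orbit segment splits into at most three consecutive parts: one in $\mathcal R=\{|\theta|\le1\}$, one of uniformly bounded duration in $\{1\le|\theta|\le3\}$, and one in $\mathcal A=\{|\theta|\ge3\}$.

The lines spanned by $\partial_{\alpha_1}$, $\Xi_1$ and $\Xi_3$ are invariant. On them $Df^t$ multiplies lengths by $1$, by $e^t$, and by $\exp(-t-\int_0^t\chi)\le e^{-t/2}$, respectively. The bundle $W$ spanned by $\partial_\theta,\partial_y,\partial_{\alpha_2},\Xi_2$ is also invariant. In this frame, a vector $w=(w_1,w_2,w_3,w_4)\in W$ evolves by
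\begin{equation}\label{eq:var}
\dot w_1=Y'w_1,\quad\dot w_2=X'w_2,\quad\dot w_3=\chi_\theta w_1+\chi_yw_2,\quad\dot w_4=\chi w_4+v'w_1-vw_3 .
\end{equation}
The rest of the proof consists of three properties.

\begin{claim}[Splitting]\label{cl:split}
There is a continuous invariant splitting $W=H\oplus U$ with $\dim U=1$. On $\mathcal R$ the line $U$ is spanned by $\partial_\theta$, and on $\mathcal A$ we have $H=\{w_4=0\}$. Moreover $|Df^tw|\ge C^{-1}e^t|w|$ for $w\in U$ and $t\ge0$.
\end{claim}

Extend $v|_{[-2,2]}$ by zero to $\R$. For $\theta\ne0$ define
\begin{equation}\label{eq:Phi}
\Phi(\theta,y)=\int_0^\infty v(e^t\theta)\,p_t(y)\,dt .
\end{equation}
This function is smooth, is even in $\theta$, and vanishes for $|\theta|\ge2$. For small $h$,
\[
\Phi(e^h\theta,\varphi_hy)=\frac1{p_h(y)}\int_h^\infty v(e^t\theta)\,p_t(y)\,dt .
\]
Differentiating at $h=0$ gives $Y\Phi_\theta+X\Phi_y=\chi\Phi-v$ for $0<|\theta|\le2$. For $|\theta|\ge2$ both sides vanish. Consequently the function $\xi_2+e^{-\alpha_2}\Phi$ is constant along orbits in the region $\theta\neq0$ of the universal cover of $M$. The kernel of its differential in $W$ is
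\begin{equation}\label{eq:H}
H=\{w\in W\colon\Phi_\theta w_1+\Phi_yw_2-\Phi w_3+w_4=0\},
\end{equation}
which is therefore an invariant bundle over $\{\theta\ne0\}$. Over the invariant set $\{\theta=0\}$ we put $H=\{w_1=0\}$.

Differentiate \eqref{eq:Phi} and substitute $s=e^t|\theta|$. For $0<|\theta|\le1$ this gives
\begin{equation}\label{eq:sign}
\theta\,\Phi_\theta(\theta,y)=-\int_1^2|v'(s)|\,p_{\log(s/|\theta|)}(y)\,ds<0 .
\end{equation}
The integrand in \eqref{eq:Phi} vanishes for $t\ge\log(2/|\theta|)$. Hence \eqref{eq:crude} and \eqref{eq:sign} imply
\[
|\Phi_\theta|\ge C^{-1}|\theta|^{-9/10},\qquad|\Phi|+|\Phi_y|\le C|\theta|^{-1/5}\qquad(0<|\theta|\le1).
\]
Dividing the equation in \eqref{eq:H} by $\Phi_\theta$, we see that $H$ is continuous at $\theta=0$. We also see that $H$ is transverse to $\partial_\theta$ throughout $\mathcal R$.

On $\mathcal R$ we have $v'=\chi_\theta=0$ and $Y'=1$. By \eqref{eq:var}, $Df^t\partial_\theta=e^t\partial_\theta$ as long as the orbit stays in $\mathcal R$. Let $U=\R\partial_\theta$ on $\mathcal R$, and extend it to $\{|\theta|<4\}$ by the flow. It is transverse to $H$ by invariance. On $\{|\theta|=4\}$ put $U=\R\,\Xi_2$.

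On $\mathcal A$ we have $H=\{w_4=0\}$, and \eqref{eq:var} reads
\begin{equation}\label{eq:varA}
\dot w_1=-3(4-|\theta|)^2w_1,\qquad\dot w_2=X'w_2,\qquad\dot w_3=0,\qquad\dot w_4=w_4 .
\end{equation}
On the compact set $\{|\theta|=3\}$, vectors of $U$ satisfy $|w|\le C|w_4|$. After a further time $t$ they satisfy
\[
|w_1|+|w_2|+|w_3|\le Ce^{-9t/10}|w_4| .
\]
The time elapsed since crossing $\{|\theta|=3\}$ tends to infinity as $|\theta|\to4$. So $U$ is continuous at $|\theta|=4$. The same estimate shows that $U$ is expanded at least by $C^{-1}e^t$ along orbit segments in $\mathcal A$. It is expanded by $e^t$ in $\mathcal R$, and the middle part of an orbit contributes a bounded factor. This proves Property \ref{cl:split}.

\begin{claim}[Center growth]\label{cl:growth}
For $t\ge0$ we have $\|Df^t|_H\|\le CG(t)$ and $\|Df^{-t}|_H\|\le C(1+t)^4$.
\end{claim}

On the compact set $\mathcal R$, the bundle $H$ is transverse to $\partial_\theta$. So for $w\in H$ the norms of $w$ and of $(w_2,w_3,w_4)$ are uniformly comparable there. In $\mathcal R$, these three components satisfy the closed system
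\[
\dot w_2=X'w_2,\qquad\dot w_3=-X''w_2,\qquad\dot w_4=-X'w_4-w_3 .
\]
Its fundamental matrix, evaluated at the initial value of $y$, is
\begin{equation}\label{eq:matrix}
\begin{pmatrix}
p_t&0&0\\
-\partial_yp_t/p_t&1&0\\
\partial_yJ_t/p_t&-J_t/p_t&1/p_t
\end{pmatrix},
\end{equation}
as one checks by differentiating in $t$. By Proposition \ref{prop:circle} its norm is at most $CG(t)$. Its determinant is $1$, so the norm of its inverse is at most $CG(t)^2$.

Now follow a vector $w\in H$ along an arbitrary orbit segment of duration $t$. During the first two parts of the segment, its norm is multiplied by at most $CG(t)$. During the part in $\mathcal A$ we have $w_4=0$, and by \eqref{eq:varA} neither $|w_1|$ nor $|w_3|$ increases. The remaining component satisfies $w_2(t)=p_t\,w_2(0)$ over the whole segment, and $p_t\le CG(t)$. This proves the first bound.

For the second, the first equation of \eqref{eq:varA} has the solution
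\[
w_1(s)=\big(1+2(4-|\theta(0)|)^2s\big)^{-3/2}w_1(0).
\]
Thus the inverse of the derivative on $H$ along the part in $\mathcal A$ has norm at most $C((1+t)^{3/2}+G(t))$. Multiplying the bounds for the three parts gives $CG(t)^2((1+t)^{3/2}+G(t))\le C(1+t)^4$. This proves Property \ref{cl:growth}.

\medskip
Set
\[
E^s=\R\,\Xi_3,\qquad E^c=H\oplus\R\,\partial_{\alpha_1},\qquad E^u=U\oplus\R\,\Xi_1 .
\]
The bundle $E^s$ is exponentially contracted and $E^u$ is exponentially expanded, while the growth on $E^c$ is polynomial in both time directions. So $f$ is partially hyperbolic, and (a) holds. Part (b) is the last property.

\begin{claim}[Merging]\label{cl:merge}
There is no foliation tangent to $E^c$ or to $E^{cs}$.
\end{claim}

On $\{|\theta|<1\}$ consider the vector field
\[
Z=-\Xi_2+\frac1{\Phi_\theta}\,\partial_\theta\quad(\theta\ne0),\qquad Z=-\Xi_2\quad(\theta=0).
\]
It is continuous, and it is tangent to $H$ by \eqref{eq:H}. Only the coordinates $\theta$ and $\xi_2$ vary along its integral curves. By \eqref{eq:sign}, $|\theta|$ is nonincreasing along them, so a curve which reaches $\{\theta=0\}$ stays there. Since $Z$ is smooth for $\theta\ne0$ and on the hypersurface $\{\theta=0\}$, each point has exactly one forward integral curve.

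Suppose that $\mathcal F$ is a foliation tangent to $E^c$ or to $E^{cs}$. Then $Z$ restricts to a continuous vector field on each plaque. By Peano's theorem in the plaque and by forward uniqueness, the forward integral curve of a point stays in the plaque of that point for a short time. In a foliation chart, the transverse coordinate along a forward integral curve is thus continuous and locally constant to the right, hence constant. So every forward integral curve of $Z$ lies in one leaf.

Consider the segment $I$ given by $0\le\theta\le\frac12$, $y=\frac12$, $\alpha=0$, $\xi=0$. Along the forward integral curve of a point of $I$ we have $\frac d{dt}\Phi=1$ as long as $\theta\ne0$. On the other hand, \eqref{eq:J} and \eqref{eq:Phi} give
\[
0\le\Phi(\theta,\tfrac12)\le\frac1{X(\frac12)}\qquad\text{for all }\theta\neq0 .
\]
The curve therefore reaches $\{\theta=0\}$ in finite time. At all times it has $\xi_2=-t$, so from then on it coincides with the curve issued from the endpoint $\theta=0$ of $I$. We conclude that $I$ lies in a single leaf.

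But $I$ is tangent to $\partial_\theta\in E^u$. Its intersection with a leaf is therefore discrete in the topology of the leaf, and hence countable. This contradiction proves Property \ref{cl:merge} and the theorem.
\end{proof}

\begin{remark}
Taking $X\equiv0$ in the construction gives $p_t=1$ and $J_t=t$. The proofs of Properties \ref{cl:split} and \ref{cl:growth} then yield a partially hyperbolic diffeomorphism with $a_n(f)$ of order $n$. By \eqref{eq:matrix}, segments in the direction $\partial_{\alpha_2}$ inside $\{\theta=0\}$ grow linearly, so $E^{cs}$ is not Lyapunov stable. Theorem \ref{thm:main} nevertheless applies to it.
\end{remark}

\begin{remark}
The two theorems show that the critical exponent of polynomial growth for the integrability of $E^{cs}$ is exactly $1$. They do not decide the rates between \eqref{eq:series} and $n(\log n)^{2+\varepsilon}$. The sharpness is one-sided, as is the hypothesis for $E^{cs}$: we have not constructed an incoherent example with almost linear growth in both time directions. Our example has an attractor and a repeller, and we do not know whether a transitive or volume-preserving one exists.
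\end{remark}

\section*{Appendix: Proof of Proposition \ref{prop:circle}}
\addcontentsline{toc}{section}{Appendix: Proof of Proposition \ref{prop:circle}}

\begin{proof}
By continuity we may assume that $0<y<1$. Put
\[
q(y)=\sin\pi y,\qquad L(y)=\frac{q(y)^{\kappa+1}}{X(y)},\qquad\ell(s)=\log^{1+1/\kappa}(2+s),
\]
so that $G(t)=(1+t)\ell(t)^2$. We write $\asymp$ for comparability up to constants independent of $y$ and $t$. The function $L$ is bounded below by a positive constant, and $\log(2+L)\asymp q^{-\kappa}$. Hence $q^{-\kappa-1}\asymp\ell(L)$. Differentiating $X=c_0\exp(-q^{-\kappa})$, we obtain
\begin{equation}\label{eq:Xbounds}
\frac1X\asymp L\,\ell(L),\qquad\frac{|X'|}X\le C\ell(L),\qquad|X''|\le CXq^{-2\kappa-2}\le C\,\frac{\ell(L)}L .
\end{equation}
Moreover $XL'=(\kappa+1)q^\kappa q'-\kappa q'$ is bounded in absolute value by some $C_*\ge1$. Write $y_s=\varphi_s(y)$, $L_s=L(y_s)$ and $X_s=X(y_s)$. Then
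\[
|L_s-L_0|\le C_*s,\qquad p_s=X_s/X_0 .
\]
We distinguish two cases.

\medskip
\emph{Case 1: $L_0\ge2C_*(1+t)$.} For $0\le s\le t$ we have $L_s\asymp L_0$, so $p_s\asymp1$ by \eqref{eq:Xbounds}. Also
\[
|X''(y_s)|\le C\,\frac{\ell(L_0)}{L_0}\le C\,\frac{\ell(t)}{1+t} .
\]
From $\partial_yp_s=p_s\int_0^sX''(y_\tau)\,p_\tau\,d\tau$ we get $|\partial_yp_s|\le C\ell(t)$. Integrating in $s$ gives $J_t\le Ct$ and $|\partial_yJ_t|\le Ct\,\ell(t)$. All the required bounds follow.

\medskip
\emph{Case 2: $L_0<2C_*(1+t)$.} Now $L_0$ and $L_t$ are at most $3C_*(1+t)$. By \eqref{eq:Xbounds},
\begin{equation}\label{eq:case2}
\frac1{X_0}+\frac1{X_t}\le C(1+t)\ell(t),\qquad\frac{|X'(y)|}{X_0}\le C\ell(t).
\end{equation}
Differentiating $p_t=X_t/X_0$ and $J_t=(y_t-y)/X_0$ with respect to $y$, we find
\[
\frac{\partial_yp_t}{p_t}=\frac{X'(y_t)-X'(y)}{X_0},\qquad\frac{J_t}{p_t}=\frac{y_t-y}{X_t},\qquad
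\frac{\partial_yJ_t}{p_t}=\frac1{X_0}-\frac1{X_t}-\frac{X'(y)}{X_0}\cdot\frac{y_t-y}{X_t} .
\]
We have $0\le y_t-y\le1$, $X\le1$ and $|X'|\le1$. So \eqref{eq:case2} bounds $p_t$, $1/p_t$ and the first two expressions by $C(1+t)\ell(t)$. It bounds the third by $C(1+t)\ell(t)^2=CG(t)$.
\end{proof}

\end{document}
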